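\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\modp}{{\rm mod}(p)}
\newcommand{\Rc}{\mathscr R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\Iq}{\mathcal A_Q(\R^n)}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
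\newcommand{\bE}{\mathbf E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bU}{\mathbf U}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\p}{\mathbf p}
\newcommand{\V}{\mathbf v}
\newcommand{\mass}{\mathbf M}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\res}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Minimizing currents mod $p$ without center manifolds]{Regularity of area minimizing currents mod $p$\\ without center manifolds}
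\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of a theorem of De Lellis, Hirsch, Marchese and Stuvard: the interior singularities of an $m$-dimensional area minimizing current $\modp$ in a $C^{3,a_0}$ submanifold form a set of Hausdorff dimension at most $m-1$, for all $p$, all $m$ and all codimensions. All our reference surfaces are classical minimal graphs. The proof needs no center manifold, no Whitney decomposition and no regularity theory for multiple valued functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview and main results}
Fix an integer $p\ge2$. Our terminology for currents $\modp$ is that of \cite[4.2.26]{Federer}. We write $\Rc_m(X)$ for the integer rectifiable $m$-currents with compact support in $X$, $\equiv$ for congruence $\modp$, and $\spt^p$ for the support $\modp$.

\begin{definition}
Let $\Omega\subset\R^{m+n}$ be open and let $\Sigma\subset\R^{m+n}$ be a complete submanifold without boundary. A current $T\in\Rc_m(\Sigma)$ is \emph{area minimizing $\modp$} in $\Omega\cap\Sigma$ if $\mass(T)\le\mass(T+T')$ whenever $T'\in\Rc_m(\Omega\cap\Sigma)$ is a boundary $\modp$. A point of $\Omega\cap\spt^p(T)\setminus\spt^p(\partial T)$ is \emph{regular} if, in some neighborhood of it, $T$ is congruent to an integer multiple of an oriented embedded $C^1$ submanifold without boundary. The other points of that set form $\sing(T)$.
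\end{definition}

The purpose of this paper is to give a simple proof of the main theorem of \cite{DHMS}.

\begin{theorem}[De Lellis, Hirsch, Marchese, Stuvard]\label{t:main}
Let $\Sigma\subset\R^{m+n}$ be a submanifold of dimension $m+\bar n$ and class $C^{3,a_0}$, $a_0>0$, and let $T\in\Rc_m(\Sigma)$ be area minimizing $\modp$ in $\Omega\cap\Sigma$. Then $\Ha^{m-1+\alpha}(\sing(T))=0$ for all $\alpha>0$.
\end{theorem}

The earlier results closest to Theorem \ref{t:main} are the following.
\begin{itemize}
\item[(a)] The case $p=2$ is due to Federer \cite{Federer70}. For $\bar n=1$ there are results of Taylor \cite{Taylor} ($p=3$, $m=2$) and White \cite{White79,White86} ($p=4$ and $p$ odd).
\item[(b)] The general proof in \cite{DHMS} adapts Almgren's program \cite{Almgren}, in the form given to it by De Lellis and Spadaro \cite{DS}. It draws on those three papers and on a separate theory of special multiple valued functions \cite{DHMSlin}.
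\item[(c)] A recent preprint of OpenAI \cite{OAI1} obtains the bound $m-1$ for every stationary integral varifold in an open set of Euclidean space. This is much more general than Theorem \ref{t:main} when $\Sigma$ is flat, but it does not cover a general $\Sigma$. The argument rests on the signed excess theorem of \cite{OAI2}, glues local minimal graphs into center manifolds, and compares the center manifolds of successive intervals of scales.
\item[(d)] For minimizing integral currents, Krummel and Wickramasekera \cite{KW} dispense with center manifolds in a large part of the analysis of branch points. They still use them where the decay to the tangent plane is quadratic or faster.
\end{itemize}

We use none of these regularity results. Let $\bd(z,r)$ be the uniform distance from $\spt(T)\cap\bB_r(z)$ to the best approximating minimal graph of small slope (Definition \ref{d:d}). Write $O(r^\infty)$ for a quantity which is $O(r^K)$ as $r\downarrow0$ for every $K$. After a localization, recorded in Assumption \ref{a:main}, Theorem \ref{t:main} follows from the next two statements.

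\begin{theorem}[Unique continuation]\label{t:uc}
Under Assumption \ref{a:main}, every point $z\in\spt(T)\cap\bB_1$ with integer density and $\bd(z,r)=O(r^\infty)$ is regular.
\end{theorem}

\begin{theorem}[Approximation to infinite order]\label{t:inf}
Under Assumption \ref{a:main}, for every $\alpha>0$, $\Ha^{m-1+\alpha}$-a.e.\ point $z\in\spt(T)\cap\bB_1$ has integer density and satisfies $\bd(z,r)=O(r^\infty)$.
\end{theorem}

The paper \cite{DHMS} contains further theorems, on points of density less than $p/2$ and on rectifiability for odd $p$. We do not reprove them.

\subsection{Plan of the paper}
Section \ref{s:guide} describes the argument and the sources of its ideas. Part \ref{p:1} collects the reductions and the classical facts that we quote. Part \ref{p:2} proves the estimates for a current close to a minimal graph. Theorem \ref{t:uc} is proved in Part \ref{p:3}, and Theorems \ref{t:inf} and \ref{t:main} in Part \ref{p:4}.

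\section{The regularity theory without center manifolds}\label{s:guide}

Suppose that $T$ lies within distance $\eps$ of a minimal graph $M$ and covers it $Q$ times.

We first show that, up to an error $\eps^{2+\gamma}$ in mass, $T$ is a Lipschitz $Q$-valued graph over $M$. This replaces Almgren's strong approximation theorem. We truncate with the maximal function of the \emph{first} power of the tilt, rather than of its square. The truncated graph is then itself a good competitor, and hole filling gives the gain $\eps^\gamma$. Truncation as a route to higher integrability is well known for elliptic systems \cite{AF,Lewis}, and a Gehring type argument was used for $2$-valued stationary graphs in \cite{HS}. The $BV$ estimate for slices comes from \cite{JS,AK,DS}, and the use of signed graphs when $p=2Q$ from \cite{DHMS,DHMSlin}.

Next we correct $M$ to a minimal graph which is $\eps^{1+a/2}$-close to the average of the sheets. This step, and the use of minimal graphs in place of planes, follow Brena, De Lellis and Franceschini \cite{BDF}; see also \cite{OAI2}.

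The main observation is that the corrected graph can stand in for a center manifold until the height has dropped to $\eps^{1+\delta}$. We correct it again earlier than that, so that consecutive graphs are useful on overlapping ranges of radii. The graphs are never glued. Each yields one three circles inequality, and these inequalities give a recursion between the radii which proves Theorem \ref{t:uc}. The inequality comes from Almgren's frequency function, computed in the manner of Garofalo and Lin \cite{GL}, with polynomial weights as in \cite{Kukavica,OAI1}.

Finally, a compactness argument shows that at each scale either $\bd$ drops by a large factor, or the points of density $Q$ have small Hausdorff content. A weighted covering then gives Theorem \ref{t:inf}. Only weak limits of quadratic quantities are needed. Blow-ups of this kind appear in \cite{HS}, and our Section \ref{s:linear} is close to the last step of \cite{OAI1}. The persistence of density $Q$ points is a variant of the capacity argument in \cite{Almgren,DS}.

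The division into approximation and unique continuation was proposed for stationary varifolds in \cite{BDD}. For minimizing integral currents in Euclidean space and one \emph{fixed} minimal surface, unique continuation is due to Brena and Decio \cite{BD}. To our knowledge, the new points here are the recursion of Section \ref{s:uc}, the proof of Theorem \ref{t:strong}, and the covering of Section \ref{s:cover}.

\section{Notation}

We write $z=(x,y)\in\R^m\times\R^n$ and $\pi_0=\R^m\times\{0\}$. Planes are identified with the orthogonal projections onto them.

\medskip
\begin{tabular}{ll}
$\bB_r(z)$, $B_r(x)$, $B^n_r$ & open balls in $\R^{m+n}$, $\R^m$, $\R^n$; the center $0$ is omitted;\\
$\bC_r(x)$ & the bounded cylinder $B_r(x)\times B^n_1$;\\
$\omega_m$, $\Ha^\sigma_\infty$ & volume of $B_1$, Hausdorff content;\\
$T_{z,r}$ & image of $T$ under $z'\mapsto(z'-z)/r$;\\
$\V(T)$, $\Theta_T$, $P$ & varifold, density and approximate tangent plane of $T$;\\
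$\bh(g,r)$ & $\sup\{|y-g(x)|:(x,y)\in\spt(T)\cap\bC_r\}$;\\
$(\Iq,\mathcal G)$ & Almgren's metric space of unordered $Q$-tuples;\\
$\bG_u$ & current associated with the graph of $u$.
\end{tabular}

\medskip
We set $a:=\min\{a_0,\frac12\}$. Unless otherwise stated, the constants $C$ depend only on $m,n,p,a$. So do the small constants $\eta_0,\gamma,\delta,\eta$, which are chosen in this order.

\part{Preliminary observations}\label{p:1}

\section{Preliminary reductions}

The manifold $\Sigma$ enters the proof only through the following properties.

\begin{assumption}\label{a:main}
$T\in\Rc_m(\R^{m+n})$ has no boundary $\modp$ in $\bB_8$. $\bA$ is a field of $\R^{m+n}$-valued symmetric bilinear forms on $\R^{m+n}$ with $\|\bA\|_{C^{1,a}}\le\eta_0$. Setting $\vec H(z,P):=P^\perp\tr_P\bA(z)$, we have
\begin{equation}\label{e:stat}
\int\big(\dv_PX+\vec H(z,P)\cdot X\big)\,d\|T\|=0\qquad\forall X\in C^1_c(\bB_8,\R^{m+n})\,.
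\end{equation}
Moreover, if $V\subset\bB_4$ is Borel and $T'\in\Rc_m(\overline\bB_4)$ satisfies $\partial T'\equiv\partial(T\res V)$, then
\begin{equation}\label{e:min}
\|T\|(V)\le\int\big(1+\dist(z,\spt(T))\big)\,d\|T'\|\,.
\end{equation}
\end{assumption}

If $|z|+4r\le4$, the assumption passes to $T_{z,r}$, with the field $r\bA(z+r\,\cdot)$.

\begin{lemma}\label{l:reduction}
Let $T$ be as in Theorem \ref{t:main} and $z\in\Omega\cap\spt(T)\setminus\spt^p(\partial T)$. Then $T_{z,r}$ satisfies Assumption \ref{a:main} for small $r$.
\end{lemma}

\begin{proof}
After the dilation, the nearest point projection $\p_\Sigma$ maps $\overline\bB_8$ into $\Omega\cap\Sigma$, and $\|D\p_\Sigma\|^m\le1+\dist(\cdot,\Sigma)$ there. A cycle $\modp$ in $\overline\bB_8$ bounds its cone, so its image under $\p_\Sigma$ is a boundary $\modp$ in $\Sigma$. For the cycle $T'-T\res V$, minimality gives $\|T\|(V)\le\mass((\p_\Sigma)_\sharp T')$, hence \eqref{e:min}. Comparing $T$ with its images under flows tangent to $\Sigma$ shows in the same way that $\V(T)$ is stationary in $\Sigma\cap\bB_8$. This is \eqref{e:stat}, with $\bA$ an extension of the second fundamental form of $\Sigma$. The extension can be chosen with $C^{1,a}$ norm $O(r)$.
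\end{proof}

Besides standard measure theory and linear elliptic theory, we use the following classical facts.
\begin{itemize}
\item[(C1)] \emph{Monotonicity} \cite{Allard,Simon}. The ratio $e^{C\|\bA\|_{C^0}r}r^{-m}\|T\|(\bB_r(z))$ is nondecreasing in $r$, and $\Theta_T\ge1$ on $\spt(T)\cap\bB_8$.
\item[(C2)] \emph{Compactness} \cite{Allard,Simon}. If $\bA_k\to0$ and the masses $\|T_k\|(\bB_8)$ are bounded, a subsequence of $\V(T_k)$ converges in $\bB_8$ to a stationary integral varifold. Supports converge locally in the Hausdorff sense, and densities are upper semicontinuous along the sequence.
\item[(C3)] \emph{Cones and stratification} \cite{Simon,White97}. A stationary integral varifold with constant mass ratio at $0$ is a cone. Its points of density at least that of the vertex form a linear subspace, along which it is invariant. Outside a set of dimension at most $m-1$, every point of $\spt(T)\cap\bB_8$ has a tangent cone which is a plane with integer multiplicity.
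\item[(C4)] \emph{Slicing and filling} \cite[4.2.26]{Federer}, \cite{Fleming}. If $T'$ is integer rectifiable and $f$ is Lipschitz, then $\partial(T'\res\{f<c\})\equiv\langle T',f,c\rangle$ outside $\spt^p(\partial T')$ for a.e.\ $c$. A cycle $\modp$ in $\Rc_{m-1}(\overline\bB_4)$ of mass $\mu<1$ is congruent to the boundary of a current in $\Rc_m(\overline\bB_4)$ of mass at most $C\mu^{1+1/m}$. (For $m=1$ such a cycle is zero.)
\item[(C5)] \emph{Lipschitz $Q$-valued maps} \cite[Theorem 1.7]{DSQ}, \cite{DSC}. An $L$-Lipschitz map from a subset of $\R^m$ to $\Iq$ has a $CL$-Lipschitz extension to $\R^m$. If $u$ is Lipschitz on a ball $B$, then $\bG_u$ has no boundary in $B\times\R^n$ and projects to $Q\cur B$.
\end{itemize}

The next lemma contains, for $T'=0$, the constancy theorem $\modp$.

\begin{lemma}\label{l:bv}
Let $B\subset\R^m$ be a ball and $k\in L^1(B,\mathbb Z)$. If $\partial(k\cur B)\equiv T'$ in $B$, with $T'$ integer rectifiable, then $|De^{2\pi ik/p}|\le C\|T'\|$ in $B$.
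\end{lemma}

\begin{proof}
The claim is local. By the definition of congruence, locally
\[
\partial(k\cur B)-T'=R_j+\partial S_j+p(R_j'+\partial S_j')
\]
with integer rectifiable currents such that $\mass(R_j)+\mass(S_j)\to0$. View $S_j$ and $S_j'$ as integer valued functions. Then $k_j:=k-S_j-pS_j'$ is $BV$, and its jumps are the multiplicities of $T'+R_j+pR_j'$. Hence $|De^{2\pi ik_j/p}|\le C(\|T'\|+\|R_j\|)$, while $e^{2\pi ik_j/p}\to e^{2\pi ik/p}$ in $L^1$.
\end{proof}

\section{Minimal graphs and flatness}

Let $F(\Lambda):=\sqrt{\det(I+\Lambda^T\Lambda)}$, and let $\cB(z,\Lambda)$ be the $y$-component of $F(\Lambda)\vec H(z,P_\Lambda)$, where $P_\Lambda$ is the graph of the linear map $\Lambda$. The graph $M$ of $g$ has mean curvature $\vec H(z,T_zM)$ exactly when
\[
\cM g:=\dv\big(DF(Dg)\big)-\cB(x,g,Dg)=0\,.
\]
We call $g\in W^{2,2m}_{\rm loc}$ \emph{minimal} if $\cM g=0$ and $|Dg|\le\eta_0$. Its graph need not lie in $\Sigma$.

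\begin{lemma}\label{l:pde}
If $\eta_0$ is small, the following hold for $0<\tau\le\frac12$.
\begin{itemize}
\item[(i)] If $g$ is minimal on $B_1$, then $\|Dg\|_{C^{2,a}(B_{1-\tau})}\le C\tau^{-3}$.
\item[(ii)] If $g,f$ are minimal on $B_r$, $r\le1$, then $|g-f|\le C(\tau r)^{-m}\|g-f\|_{L^1(B_r)}$ on $B_{(1-\tau)r}$.
\item[(iii)] If $\frac12\le R\le4$ and $\|f\|_{C^2(B_R)}+\|\bA\|_{C^{1,a}}$ is small enough, there is a minimal $g$ on $B_R$ with $\|g-f\|_{C^1}\le C\|\cM f\|_{C^0}$.
\item[(iv)] Let $\frac12<R\le1$, let $\|g\|_{C^3(B_R)}\le\eta_0$, and let $\cL$ be the linearization of $\cM$ at $g$. The Dirichlet problems for $\cL$ and its adjoint $\cL^*$ are uniquely solvable in $W^{1,2}(B_R)$, and
\[
\|\varphi\|_{C^1}\le C\|\cL^*\varphi\|_{L^\infty}\ \text{ if }\varphi\in W^{1,2}_0\,,\qquad \|\omega\|_{C^2(B_{R-\tau})}\le C\tau^{-m-2}\|\omega\|_{L^1(B_R)}\ \text{ if }\cL\omega=0\,.
\]
\end{itemize}
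\end{lemma}

\begin{proof}
These are the $L^q$ and Schauder estimates for small perturbations of the Laplacian \cite[Chapters 5 and 7]{GM}. Indeed $D^2F(0)$ is the identity, while $\cB$ is small, $C^{1,a}$ in $z$ and smooth in $\Lambda$. For (i), the equation $D^2F(Dg):D^2g=\cB$ gives a $W^{2,2m}$ bound, hence a $C^{1,1/2}$ bound, and then we apply the Schauder estimates twice. For (ii), $g-f$ solves a linear system whose coefficients, on interior balls of radius $\tau r/2$ scaled to unit size, are bounded in $C^{0,a}$. For (iii), $\varphi\mapsto\varphi-\Delta^{-1}\cM(f+\varphi)$ is a contraction on a small ball of $W^{2,2m}\cap W^{1,2}_0$. In (iv), all coefficients of $\cL-\Delta$ and $\cL^*-\Delta$ are small in $C^{0,a}$.
\end{proof}

\begin{definition}\label{d:d}
Take any orthonormal coordinates with origin $z$, and any minimal $g$ on $B_r$ in these coordinates. The graph of $g$ is a \emph{sheet} for $\bB_r(z)$, and its \emph{error} is the supremum of $|y-g(x)|$ over $\spt(T)\cap\bB_r(z)$. We let $\bd(z,r)$ be the infimum of the errors of all sheets.
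\end{definition}

By restriction, $\bd(z',r')\le\bd(z,r)$ if $\bB_{r'}(z')\subset\bB_r(z)$. By Lemma \ref{l:pde}(iii) with $f=0$ and scaling, $\bd(z,r)\le2r$ for small $r$.

\begin{definition}\label{d:flat}
Let $T$ satisfy Assumption \ref{a:main}, let $g$ be minimal on $B_1$, and let $0<\eps\le\eta$. The triple $(T,g,\eps)$ is \emph{$\eta$-flat} if, for some integer $1\le Q\le\frac p2$,
\begin{gather}
\|\bA\|_{C^{1,a}}\le\eta\,,\qquad x_\sharp(T\res\bC_1)\equiv\pm Q\cur{B_1}\,,\qquad\|T\|(\bC_1)\le(Q+\eta)\omega_m\,,\label{e:flatT}\\
\|g\|_{C^3(B_1)}\le\eta\,,\qquad\bh(g,1)\le\eps\,.\label{e:flatg}
\end{gather}
\end{definition}

In this case $\spt(T)\cap\bC_1$ meets every vertical fiber over $B_1$. For a.e.\ $x\in B_1$ the slice of $T\res\bC_1$ over $x$ is a nonzero sum $\sum_i\theta_i\cur{(x,y_i)}$ with distinct $y_i$. We define its \emph{average} as $\bar y(x):=\sum_i|\theta_i|y_i/\sum_i|\theta_i|$.

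\begin{lemma}\label{l:flat}
Let $T_k$ satisfy Assumption \ref{a:main} with $\|\bA_k\|_{C^{1,a}}\to0$, and let $\V(T_k)$ converge in $\bB_8$ to $\pi_0$ with multiplicity $Q\ge1$. Let $M_k$ be sheets for $\bB_4$ with errors at most $\eps_k$, where $0<\eps_k\to0$. Then, for large $k$, $M_k$ contains the graph of a map $g_k:B_1\to\R^n$ such that $(T_k,g_k,2\eps_k)$ is $\eta_k$-flat, with this $Q$ and with $\eta_k\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:pde}(i), every subsequence of $M_k$ has a further subsequence converging locally in $C^3$ to a graph over some plane. By (C2) the limit contains $B_4\times\{0\}$. So, near $\overline B_1\times\{0\}$, $M_k$ is the graph of a map $g_k\to0$ in $C^3$. This gives \eqref{e:flatg}.

The mass bound is clear. By Lemma \ref{l:bv}, $x_\sharp(T_k\res\bC_2)\equiv Q_k\cur{B_2}$ with $|Q_k|\le\frac p2$. Choose $r_k\in(1,2)$ so that the slices of $T_k\res\bC_2$ at $|x|=r_k$ have bounded mass. Joining each slice vertically to its projection on $\pi_0$ gives a current of mass $o(1)$. Adding $Q_k\cur{B_{r_k}}$ to it gives a competitor in \eqref{e:min} for $V=\bC_{r_k}$. Therefore
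\[
|Q_k|\,\omega_mr_k^m\le\|T_k\|(\bC_{r_k})\le|Q_k|\,\omega_mr_k^m+o(1)\,,
\]
and $|Q_k|=Q$ for large $k$.
\end{proof}

\part{Approximation over a minimal graph}\label{p:2}

Throughout this part and in Section \ref{s:three}, $(T,g,\eps)$ is $\eta$-flat and $M$ is the graph of $g$. Reversing the orientation of $T$ if needed, we take the sign $+$ in \eqref{e:flatT}. We set
\[
\kappa:=\|D^2g\|_{C^1}+\|\bA\|_{C^{1,a}}\,,\qquad s:=\eps^\delta\,,\qquad\delta:=\frac{\min\{\gamma,a\}}{100(m+2)}\,,
\]
where $\gamma\le\frac1{36}$ is determined, independently of $\delta$, in the proof of Theorem \ref{t:strong}.

\section{First variations}

Orthonormalizing the gradients of the components of $y-g(x)$ gives a $C^2$ normal frame $\nu_1,\dots,\nu_n$ of $M$. The map $\Phi(\xi,v):=(\xi,g(\xi))+\sum_iv_i\nu_i(\xi)$ is $C^1$-close to the identity on $\bC_1$, and we use $(\xi,v)$ as coordinates on its image. Put
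\[
\p:=(\xi,g(\xi))\,,\qquad N:=z-\p(z)\,,\qquad\bU_r:=\Phi(B_r\times B^n_{2\eps})\quad\text{for }r\le1-4\eps\,.
\]
On $\spt(T)\cap\bC_{1-2\eps}$ we have $|x-\xi|\le|N|\le|y-g(x)|\le2|N|$. We identify $M$ with $B_1$ through $\xi$. The symbols $\nabla$, $\dv$, $\vol$ refer to the metric of $M$, and objects defined on $M$ are evaluated at $\p(z)$.

Lemma \ref{l:bv} and the affine homotopy from $x$ to $\xi$ give $\xi_\sharp(T\res\bU_r)\equiv Q\cur{B_r}$. Since $Q\le\frac p2$, the slice $T_\xi$ of $T$ over a.e.\ $\xi$ has mass $\bn(\xi)\ge Q$. We set
\[
\cN(r):=\int_{B_r}(\bn-Q)\,d\vol\,.
\]

Let $\Pi$, $A$, $H_M$ be the tangent plane, second fundamental form and mean curvature of $M$. Let $A_\nu$ be the shape operator, defined by $A_\nu e\cdot e'=A(e,e')\cdot\nu$. Set $H_T:=\vec H(z,P)$ and
\[
W:=I-A_N\,,\quad S:=\Pi P^\perp\Pi\,,\quad t^2:=\tr S=\tfrac12|P-\Pi|^2\,,\quad b:=\Pi PN\,,\quad\se:=t^2+|N|^2\,,
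\]
where $W$ and $S$ act on $\Pi$. We call $t\ge0$ the \emph{tilt}. For $Y$ tangent to $M$ we have $b\cdot Y=-N\cdot P^\perp Y$, so
\begin{equation}\label{e:cs}
(b\cdot Y)^2\le|N|^2S(Y,Y)\,.
\end{equation}
Differentiating $z=\p+N$ gives $D\p=W^{-1}\Pi$. So the Jacobian of $\p$ on $P$ is $J=\sqrt{\det(I-S)}/\det W$, and
\begin{equation}\label{e:J}
J=1+H_M\cdot N-\tfrac12t^2+O(t^4+\kappa|N|^2)\,,\qquad J\le(1+C\eps)\big(1-\tfrac{t^2}{2m}\big)\,.
\end{equation}
By the area formula, $\xi_\sharp(J\|T\|)=\bn\vol$. Finally, $|A|+|\nabla A|\le C\kappa$ and, since $g$ is minimal,
\begin{equation}\label{e:H}
|H_T-H_M|\le C\kappa(t+|N|)\,.
\end{equation}

\begin{lemma}\label{l:var}
The function $\sff:=\dv_PN+H_T\cdot N$ satisfies
\begin{equation}\label{e:f}
|\sff-t^2|\le C\kappa|N|(t+|N|)\,,\qquad\text{hence}\qquad\sff\ge\tfrac12t^2-C\kappa|N|^2\,.
\end{equation}
Let the function $\psi$ and the tangent field $Y$ be $C^1$ and supported in $B_{1-4\eps}$. Then, with unmarked integrals taken with respect to $\|T\|\res\bU_{1-4\eps}$,
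\begin{align}
\Big|\int\psi\,\sff+b\cdot\nabla\psi\Big|&\le C\eps\int\se\,|\nabla\psi|\,,\label{e:V1}\\
\Big|\int|N|^2\dv Y+2b\cdot Y\Big|&\le C\eps\int\se\,(|Y|+|\nabla Y|)\,,\label{e:V2}
\end{align}
\begin{multline}\label{e:V3}
\Big|\int\big(\tfrac12t^2\dv Y-S:\nabla Y\big)+\int_M(\bn-Q)\dv Y\,d\vol\Big|\\
\le C\int\kappa\,\se\,|Y|+(t^4+\kappa|N|^2)|\nabla Y|\,.
\end{multline}
\end{lemma}

\begin{proof}
We have
\[
\dv_PN=m-\tr\big(W^{-1}(I-S)\big)=t^2-H_M\cdot N+O(\kappa|N|t^2+\kappa|N|^2)\,,
\]
so \eqref{e:f} follows from \eqref{e:H}. Since $|v|\le\eps$ on the support, the test fields below can be cut off in $v$ at no cost. For \eqref{e:V1}, test \eqref{e:stat} with $\psi N$: the integrand is $\psi\,\sff+W^{-1}b\cdot\nabla\psi$. For \eqref{e:V2}, test with $|N|^2Y$: the integrand is $2b\cdot Y+|N|^2\big[\dv Y+O\big((t+|N|)(|Y|+|\nabla Y|)\big)\big]$.

For \eqref{e:V3} we test with $X:=(1+\chi)WY$, where $\chi:=H_M\cdot N$. (The lift $WY$ is also used in \cite{OAI2}.) Given a vector $e$, write $e':=D\p\,e$ and $e^\perp:=\Pi^\perp e$. The normal part of $D_eN$ is $e^\perp$, so
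\[
D_e(WY)=W\nabla_{e'}Y-A_{e^\perp}Y-(\nabla_{e'}A)_NY+A(e',WY)\,.
\]
Take the scalar product with $e$. The second and fourth terms contribute
\[
e^\perp\cdot\big[A(e',WY)-A(We',Y)\big]=O(\kappa|e^\perp||e||N||Y|)\,.
\]
Now sum over an orthonormal basis of $P$, for which $\sum\Pi e\otimes\Pi e=I-S$ and $\sum|e^\perp|^2=t^2$. Using $\tr(W\,\nabla Y\,W^{-1})=\dv Y$ and the Codazzi equation, we get
\[
\dv_P(WY)=\dv Y-S:\nabla Y-N\cdot\nabla^\perp_YH_M+O\big(\kappa\,\se|Y|+\kappa|N|t^2|\nabla Y|\big)\,.
\]
The derivative of $\chi$ in the direction $PWY$ is $N\cdot\nabla^\perp_YH_M-H_M\cdot P^\perp WY+O(\kappa\,\se|Y|)$. Since $H_T\perp P$, we conclude that
\[
\dv_PX+H_T\cdot X=(1+\chi)\dv Y-S:\nabla Y+(H_T-H_M)\cdot P^\perp WY+O\big(\kappa\,\se|Y|+\kappa|N|t^2|\nabla Y|\big)\,.
\]
The third term is $O(\kappa\,\se|Y|)$ by \eqref{e:H}. By \eqref{e:J} we may replace $1+\chi$ with $J+\frac12t^2$. Finally, $\int J\dv Y\,d\|T\|=\int_M(\bn-Q)\dv Y\,d\vol$.
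\end{proof}

The following tilt and height bounds correspond to those of \cite{BDF}.

\begin{corollary}
If $8\eps\le\tau<1$, $z\in\spt(T)$ and $\bB_r(z)\subset\bC_{1-2\eps}$ with $r\le\frac14$, then
\begin{equation}\label{e:cacc}
\int_{\bU_{1-\tau}}\se\,d\|T\|\le C\tau^{-2}\eps^2\,,
\end{equation}
\begin{equation}\label{e:mean}
|N(z)|^2\le Cr^{-m}\int_{\bB_r(z)}|N|^2\,d\|T\|\,.
\end{equation}
\end{corollary}

\begin{proof}
For \eqref{e:cacc}, let $\psi$ in \eqref{e:V1} be the square of a cutoff, and use \eqref{e:f} and $|b|\le t|N|$. Next, $N$ is the gradient of $\frac12|N|^2$, so $2\,\sff$ is the weak Laplacian of $|N|^2$ on $\V(T)$. It is at least $-C|N|^2$. The monotonicity identity with weight $|N|^2$ \cite[\S18]{Simon} then shows that $e^{Cr}r^{-m}\int_{\bB_r(z)}|N|^2d\|T\|$ is nondecreasing. As $\Theta_T(z)\ge1$, this gives \eqref{e:mean}.
\end{proof}

\section{Lipschitz truncation}

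\begin{proposition}\label{p:trunc}
Let $\frac12\le R\le1-4\eps$ and $\eps^{1/2}\le\lambda\le\frac12$. There are a Borel set $K\subset B_R$ and a $C\lambda$-Lipschitz map $u=\sum_i\cur{u_i}:B_R\to\Iq$, with $|u_i|\le\eps$, such that:
\begin{itemize}
\item[(i)] the current $\Gamma:=\Phi_\sharp\bG_u$ satisfies $\|\Gamma\|=\|T\|$ over $K$;
\item[(ii)] reversing the orientation of $\Gamma$ on a suitable set gives a current $\Gamma'$ which has no boundary $\modp$ in $\bU_R$ and is congruent to $T$ over $K$;
\item[(iii)] we have
\[
|B_R\setminus K|+\|T\|(\bU_R\cap\{\xi\notin K\})\le C\cN(R)+\frac C\lambda\int_{\bU_R\cap\{t>\lambda\}}t\,d\|T\|\,.
\]
\end{itemize}
\end{proposition}

\begin{proof}
We restrict $T$ to $\bU_R$ and regard the slices $T_\xi$ as $0$-currents in the variable $v$.

\smallskip
{\bf Step 1: the set $K$.} Consider the following measures on $B_R$:
\[
\nu:=\xi_\sharp\big(|Dv\,P|\,\|T\|\big)\,,\qquad\nu':=\lambda(\bn-Q)\vol+\xi_\sharp\big(t\,\|T\|\res\{t>\lambda\}\big)\,.
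\]
We have $|Dv\,P|\le t+C\eps$, and $J\ge\frac12$ where $t\le\lambda$. Hence $\nu\le C\lambda\vol+C\nu'$. Let $K$ be the set where $\bn=Q$ and the maximal function of $\nu'$ is at most $\lambda$. We remove from $K$ a null set carrying $\xi_\sharp(\|T\|\res\{J=0\})$, so that over $K$ the current is determined by its slices. We also remove the null sets of Step 2. The weak $L^1$ estimate gives the bound on $|B_R\setminus K|$ in (iii). The mass over $B_R\setminus K$ is at most $2\int_{B_R\setminus K}\bn\,d\vol+\|T\|(\{t>\lambda\})$, which gives the rest of (iii).

For $\xi\in K$ the slice has mass $Q$, and its multiplicities add up to $Q$ $\modp$. Thus $T_\xi=\pm u(\xi)$ with $u(\xi)\in\Iq$, and the minus sign can occur only if $p=2Q$.

\smallskip
{\bf Step 2: the Lipschitz bound.} Let $\psi$ be the distance from a finite subset of $\mathbb Q^n$. Let $k_c(\xi)$ be the sum of the multiplicities of $T_\xi$ in $\{\psi<c\}$, and put $\chi_c:=e^{2\pi ik_c/p}$. Then $k_c\cur{B_R}=\xi_\sharp(T\res\{\psi(v)<c\})$. By (C4), Lemma \ref{l:bv} and the coarea formula, $\int|D\chi_c|\,dc\le C\nu$. The Riesz potential estimate \cite[Lemma 7.16]{GT} gives, at Lebesgue points $\xi,\xi'$ of $\chi_c$ and with $d=|\xi-\xi'|$,
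\[
|\chi_c(\xi)-\chi_c(\xi')|\le C\sum_{\zeta\in\{\xi,\xi'\}}\int_{B_{2d}(\zeta)\cap B_R}|\cdot-\zeta|^{1-m}\,d|D\chi_c|\,.
\]
We integrate in $c$ and recall that the maximal function of $\nu$ is at most $C\lambda$ on $K$. After discarding a null set for each of the countably many $\psi$, we obtain
\begin{equation}\label{e:levels}
|\{c:k_c(\xi)\not\equiv k_c(\xi')\}|\le C_1\lambda|\xi-\xi'|\qquad\forall\,\xi,\xi'\in K\,.
\end{equation}

Fix $\xi\ne\xi'$ in $K$ and set $\ell:=3C_1\lambda|\xi-\xi'|$. Divide the points of $u(\xi)$ and $u(\xi')$ into clusters by joining any two at distance at most $\ell$. Each cluster has diameter at most $2Q\ell$. Suppose that a cluster contains $q$ points of $u(\xi)$ and $q'$ points of $u(\xi')$. Choose $\psi$ within $\ell/4$ of the distance from this cluster. For $\ell/4<c<3\ell/4$, the set $\{\psi<c\}$ contains the cluster and none of the other points. So \eqref{e:levels} gives $q\equiv q'$ if the two slices have the same sign, and $q\equiv-q'$ otherwise.

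In the first case $q=q'$. In the second case $0<q+q'\le2Q\le p$ forces $q=q'=Q$, and there is only one cluster. In both cases $\mathcal G(u(\xi),u(\xi'))\le C\ell$. Let $\bar u$ be the barycenter of $u$ and $|\mathring u|^2:=\sum_i|u_i-\bar u|^2$. The argument also shows that $\varsigma:=\pm|\mathring u|$, with the sign of the slice, is $C\lambda$-Lipschitz on $K$.

\smallskip
{\bf Step 3: extension.} Extend $u$ by (C5) and project its values onto $\overline B{}^n_\eps$. If $p>2Q$, take $\Gamma'=\Gamma$. If $p=2Q$, extend $\varsigma$ too. For a $C\lambda$-Lipschitz function $c\ge0$, the map
\[
u^c:=\sum_i\cur{\bar u+\min\{1,c/|\mathring u|\}(u_i-\bar u)}
\]
is $C\lambda$-Lipschitz, because we have projected $(u_i-\bar u)_i\in\R^{nQ}$ onto the ball of radius $c$. Our final map is $u^{|\varsigma|}$, which equals $u$ on $K$. We reverse the orientation of its graph over $\{\varsigma<0\}$. Let $\varsigma^-:=\max\{-\varsigma,0\}$. Since $u^{\varsigma^-}=Q\cur{\bar u}$ on $\{\varsigma\ge0\}$, the result is congruent modulo $2Q$ to $\bG_{u^{|\varsigma|}}-2\bG_{u^{\varsigma^-}}$, which has no boundary over $B_R$. Over $K$ its slices are congruent to those of $T$; where $\varsigma=0$ this holds because $Q\equiv-Q$.
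\end{proof}

\section{Strong approximation}

\begin{theorem}\label{t:strong}
There is $\gamma>0$ such that the following holds if $\eta$ is small. There is $u:B_{1-s}\to\Iq$, with $|u_i|\le\eps$ and $\Lip(u)\le C\eps^\gamma$, for which $\Gamma:=\Phi_\sharp\bG_u$ satisfies
\begin{equation}\label{e:strong}
\big|\|T\|-\|\Gamma\|\big|(\bU_{1-s})+\cN(1-s)+\int_{\bU_{1-s}}t^4\,d\|T\|\le\eps^{2+\gamma}\,.
\end{equation}
\end{theorem}

\begin{proof}
Set $R_0:=1-\frac s2$, $\beta:=\frac1{12m}$ and
\[
\mathcal F(R,\lambda):=\int_{\bU_R\cap\{t>\lambda\}}t^2\,d\|T\|\,,\qquad E:=\eps^2+\cN(R_0)+\mathcal F(R_0,0)\,.
\]
By \eqref{e:flatT}, \eqref{e:J} and \eqref{e:cacc}, $E\le C(\eta+s)$, which is as small as we wish.

\smallskip
{\bf Step 1: comparison.} Let $E^{2\beta}\le\lambda\le E^\beta$, so that $\lambda^2\ge\eps$. Let $\frac34\le R\le R_0$ and $R':=R-E^\beta$. Apply Proposition \ref{p:trunc}. The part of $T-\Gamma'$ over $B_R\setminus K$ has no boundary $\modp$ in $\bU_R$, and its mass is at most $CE/\lambda^2$. For some $r\in(R',R)$, its slice at $|\xi|=r$ is therefore a cycle $\modp$ of mass at most $CE^{1-5\beta}$. By (C4), this cycle has a filling $T''$ of mass at most $CE^{1+\beta}$.

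Use \eqref{e:min} with $V:=\bU_r\cap\{\xi\notin K\}$ and $T':=\Gamma'\res V+T''$. The tilt of $\Gamma$ is at most $C_2\lambda$, and $\Gamma$ lies within $2\eps$ of $\spt(T)$. Estimating both masses by \eqref{e:J}, we get
\[
(1-C\eps)\int_{B_r\setminus K}\bn\,d\vol+\frac1{2m}\int_Vt^2\,d\|T\|\le\|T\|(V)\le(1+C\lambda^2)\,Q\vol(B_r\setminus K)+CE^{1+\beta}\,.
\]
Over $K$ we have $\bn=Q$ and $t\le C_2\lambda$. Using Proposition \ref{p:trunc}(iii) and $\lambda^2\cN(R)\le E^{1+\beta}$, we conclude that
\begin{equation}\label{e:reverse}
\cN(R')+\mathcal F(R',C_2\lambda)\le C_3\,\lambda\int_{\bU_R\cap\{t>\lambda\}}t\,d\|T\|+CE^{1+\beta}\,.
\end{equation}

\smallskip
{\bf Step 2: hole filling.} Let $C_4:=\max\{2,C_2,2C_3\}$, $\lambda_k:=C_4^kE^{2\beta}$, $R_k:=R_0-kE^\beta$ and $\mathcal F_k:=\mathcal F(R_k,\lambda_k)$. Let $k_0$ be the largest integer with $\lambda_{k_0}\le E^\beta$. It is comparable to $|\log E|$. We have $\lambda_kt\le t^2$ where $t>\lambda_k$, and $\lambda_kt\le t^2/C_4$ where $t>\lambda_{k+1}$. So for $k\le k_0$ the estimate \eqref{e:reverse} gives
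\[
\cN(R_{k+1})+\tfrac12\mathcal F_{k+1}\le C_3(\mathcal F_k-\mathcal F_{k+1})+CE^{1+\beta}\,.
\]
In particular $\mathcal F_{k+1}\le\frac{2C_3}{2C_3+1}\mathcal F_k+CE^{1+\beta}$. Iterating, we find $0<\gamma\le\beta/3$, depending only on $\beta,C_3,C_4$, such that
\begin{equation}\label{e:gain}
\cN(R_*)+\mathcal F(R_*,E^\beta)\le CE^{1+3\gamma}\,,\qquad R_*:=R_{k_0+1}\ge R_0-E^\gamma\,.
\end{equation}
It follows that $\int_{\bU_{R_*}}t^4\,d\|T\|\le CE^{1+\gamma}$. Moreover, Proposition \ref{p:trunc} with $R=R_*$ and $\lambda=E^\gamma$ gives a current $\Gamma$ with $\big|\|T\|-\|\Gamma\|\big|(\bU_{R_*})\le CE^{1+\gamma}$.

\smallskip
{\bf Step 3: the size of $E$.} Choose a smooth function $\zeta$, constant near $0$, which for $r\ge\frac12$ is the product of $r^{-m-1}$ and a nonincreasing cutoff. The cutoff equals $1$ up to $R_0$ and vanishes beyond $1-\frac s4$. Let $Y$ be the coordinate field $\zeta(|\xi|)\,\xi$ divided by the density of $\vol$. Then $\|Y\|_{C^1}\le C/s$ and $\dv Y\,d\vol=(m\zeta+|\xi|\zeta')\,d\xi$. The function $m\zeta+r\zeta'$ is bounded on $[0,\frac12]$, at most $-1$ on $[\frac12,R_0]$, and nonpositive beyond. Since $\bn\ge Q$, the estimates \eqref{e:V3} and \eqref{e:cacc} give
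\[
\cN(R_0)\le C\cN(\tfrac12)+Cs^{-3}\eps^2\,.
\]
By \eqref{e:gain} and \eqref{e:cacc}, $E\le CE^{1+3\gamma}+Cs^{-3}\eps^2$, and thus $E\le C\eps^{2-3\delta}$. For small $\eta$ this implies $E^\gamma\le\eps^\gamma\le\frac s2$ and $CE^{1+\gamma}\le\eps^{2+\gamma}$.
\end{proof}

\begin{remark}\label{r:vertical}
We will also view $\Gamma$ in the coordinates $(x,y)$. In $\bC_{1-2s}$ it has no boundary and projects to $Q\cur{B_{1-2s}}$. Its tangent planes are positively oriented graphs over $\pi_0$, with slope at most $C(\eta+\eps^\gamma)$. So over a.e.\ $x$ it has exactly $Q$ points $y_i$, counted with multiplicity, with slopes $\Lambda_i$. Testing $\partial\Gamma=0$ shows that for $\psi\in C^1$ the function $\sum_i\psi(x,y_i)$ is Lipschitz, with differential $\sum_i(D_x\psi+D_y\psi\,\Lambda_i)$.

Set $w_i:=y_i-g$, $Dw_i:=\Lambda_i-Dg$ and $\bar w:=\frac1Q\sum_iw_i$. Then $|w_i|\le2\eps$ and $|Dw_i|^2\le C\se$, with $\se$ computed on $\Gamma$. Tangent planes agree a.e.\ on the common part of $\|T\|$ and $\|\Gamma\|$. By the area formula, the unsigned vertical slices of $T$ and $\Gamma$ agree outside a set of measure at most $\eps^{2+\gamma}$. Hence
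\begin{equation}\label{e:w}
\int_{B_{1-\tau}}\sum_i|Dw_i|^2\le C\tau^{-2}\eps^2\quad\text{for }\tau\ge2s\,,\qquad\|\bar y-g-\bar w\|_{L^1(B_{1-2s})}\le C\eps^3\,.
\end{equation}
\end{remark}

\section{Centering the minimal graph}

\begin{proposition}\label{p:center}
If $\eta$ is small, there is a minimal map $g^*$ on $B_{1-5s}$ with
\begin{equation}\label{e:center}
\|g^*-g\|_{C^3}\le\eps^{a/6}\,,\qquad\|g^*-\bar y\|_{L^1}\le\eps^{1+a/2}\,.
\end{equation}
Moreover, for every minimal $f$ on $B_r$ with $r\le1-5s$, and every $0<\tau\le\frac12$,
\begin{equation}\label{e:best}
\bh(g^*,(1-\tau)r)\le C\tau^{-m}\big(\bh(f,r)+r^{-m}\eps^{1+a/2}\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Test \eqref{e:stat} with $(0,\varphi(x))$, and use \eqref{e:strong} to replace $T$ with $\Gamma$. We get
\[
\Big|\int\sum_i\big(DF(\Lambda_i):D\varphi+\cB(x,y_i,\Lambda_i)\cdot\varphi\big)\,dx\Big|\le C\eps^2\|\varphi\|_{W^{1,\infty}}\,.
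\]
By mollification this holds for all Lipschitz $\varphi$ vanishing outside $B_{1-3s}$. Subtract $Q$ times the equation of $g$ and expand at $(x,g,Dg)$. The linear terms involve only $\bar w$, and the remainder is at most $C\sum_i(|Dw_i|^2+|w_i|^{1+a})$. By \eqref{e:w},
\[
|\langle\cL\bar w,\varphi\rangle|\le C\eps^{1+a}\|\varphi\|_{W^{1,\infty}}\,.
\]

Solve $\cL\omega=0$ in $B_{1-3s}$ with boundary values $\bar w$. Given a bounded $\psi$, test the last inequality with the solution $\varphi\in W^{1,2}_0$ of $\cL^*\varphi=\psi$. By Lemma \ref{l:pde}(iv), this yields $\|\bar w-\omega\|_{L^1}\le C\eps^{1+a}$. In particular $\|\omega\|_{L^1}\le C\eps$, so on $B_{1-4s}$
\[
\|\omega\|_{C^2}\le Cs^{-m-2}\eps\,,\qquad\|\cM(g+\omega)\|_{C^0}\le C\|\omega\|_{C^2}^{1+a}\le\eps^{1+3a/4}\,.
\]
Lemma \ref{l:pde}(iii) gives a minimal $g^*$ on $B_{1-4s}$ with $\|g^*-g-\omega\|_{C^1}\le C\eps^{1+3a/4}$. Together with \eqref{e:w}, this proves the second estimate in \eqref{e:center}. The first follows by interpolation between $\|g^*-g\|_{C^1}\le\eps^{1/2}$ and $\|g^*-g\|_{C^{3,a}(B_{1-5s})}\le Cs^{-3}$.

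Finally, $|f-\bar y|\le\bh(f,r)$ a.e.\ on $B_r$. So $\|g^*-f\|_{L^1(B_r)}\le Cr^m\bh(f,r)+\eps^{1+a/2}$, and \eqref{e:best} follows from Lemma \ref{l:pde}(ii).
\end{proof}

\part{Unique continuation}\label{p:3}

\section{Frequency function and three circles}\label{s:three}

\begin{proposition}\label{p:three}
Let $\eta$ be small and assume $|Dg(0)|\le s$. There is a function $h>0$ on $[s,1-s]$ with the following properties.
\begin{itemize}
\item[(i)] If $10s\le\tau\le\frac12$ and $s\le r\le1-\tau$, then
\[
C^{-1}\tau^{m+2}\,\bh(g,(1-\tau)r)\le h(r)\le C\,\bh(g,(1+\tau)r)+\eps^{1+\delta}\,.
\]
\item[(ii)] If $s\le\rho_3<\rho_2<\rho_1\le1-s$ and $\bar\kappa:=\kappa+s$, then
\[
\frac{\log\big(h(\rho_2)/h(\rho_3)\big)}{\log(\rho_2/\rho_3)}\le(1+C\bar\kappa)\,\frac{\log\big(h(\rho_1)/h(\rho_2)\big)}{\log(\rho_1/\rho_2)}+C\bar\kappa\,.
\]
\end{itemize}
\end{proposition}

\begin{proof}
On $M$ define
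\[
\varrho^2:=|\xi|^2+|Dg(0)\xi|^2\,,\quad\mu:=|\nabla\varrho|^2\,,\quad Z:=\mu^{-1}\varrho\nabla\varrho\,,\quad\phi:=(1-\varrho^2/r^2)_+\,.
\]
Here $\varrho$ is the norm of $\xi$ in the metric of $M$ frozen at $0$, and the derivatives of that metric are $O(\kappa)$. Hence $\mu=1+O(\kappa\varrho)$ and $|\nabla\mu|\le C\kappa$. The fields $Z$ and $\mu Z$ are $C^1$, with covariant derivatives $I+O(\kappa\varrho)$. Where $\phi>0$ we have exactly
\[
\nabla\phi=-2r^{-2}\mu Z\,,\qquad Z\cdot\nabla\phi=-r\partial_r\phi=-2(1-\phi)\,.
\]
For $s\le r\le1-s$ we define, integrating with respect to $\|T\|\res\bU_{1-s}$,
\begin{gather*}
\bH:=\eps^{2+2\delta}r^m+\int\phi^2\mu|N|^2\,,\qquad\bD:=\int\phi^3\,\sff\,,\qquad\bD_0:=\int\phi^3t^2\,,\\
\bE:=\int\phi^2\mu\,b\cdot Z\,,\qquad\bR:=\int\phi^2\mu\,S(Z,Z)\,,\qquad\bI:=\frac{r^2\bD}{6\bH}\,,\qquad h:=(r^{-m}\bH)^{1/2}\,.
\end{gather*}

{\bf Step 1: proof of (i).} The upper bound holds because $|x|\le\varrho+\eps$ on the support and, by \eqref{e:strong}, $\|T\|(\bU_r)\le Cr^m$. For the lower bound, let $z\in\spt(T)\cap\bC_{(1-\tau)r}$. Since $\varrho\le(1+s)|\xi|$ and $\eps\le sr$, we have $\phi\ge\tau/2$ on $\spt(T)\cap\bB_{\tau r/4}(z)$. Now apply \eqref{e:mean} on this ball.

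\smallskip
{\bf Step 2: variational identities.} The first summand of $\bH$ ensures that $\eps^{2+\gamma}\le\bar\kappa r^2\bH$. By \eqref{e:cacc} and \eqref{e:strong}, the quantities $\eps\int\se$, $\int t^4$ and $\cN(1-s)$ are therefore all at most $\bar\kappa r^2\bH$. Use \eqref{e:V1} with $\psi=\phi^3$, \eqref{e:V2} with $Y=\phi^2\mu Z$, and \eqref{e:V3} with $Y=\phi^3Z$. In the last case $|\nabla Y|\le C\phi^2$. We obtain, in this order,
\begin{align}
r^2\bD&=6\bE+O(\bar\kappa r\bH)\,,\label{e:I1}\\
r\bH'&=m\bH+2\bE+O(\bar\kappa r\bH)\,,\label{e:I2}\\
r\bD_0'&=(m-2)\bD_0+12r^{-2}\bR+O(\bar\kappa r\bD_0+\bar\kappa\bH)\,.\label{e:I3}
\end{align}

\smallskip
{\bf Step 3: monotonicity.} By \eqref{e:f}, $\bI\ge-\frac12$ and $r^2\bD_0\le C(1+\bI)\bH$. Put $\Upsilon:=\max\{|\bI|,(\bR/\bH)^{1/2}\}$. By \eqref{e:cs} we have $\bE^2\le\bH\bR$, so \eqref{e:I1} gives $(\bR/\bH)^{1/2}\ge\Upsilon-C\bar\kappa r$. From \eqref{e:I3},
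\[
r^2\int\phi^2t^2=r^2\big(\bD_0+\tfrac r6\bD_0'\big)\le C(1+\Upsilon)^2\bH\,.
\]
Thus \eqref{e:f} and the Cauchy--Schwarz inequality give
\[
r^2|\bD-\bD_0|+r^3|\bD'-\bD_0'|\le C\kappa r^2\int\phi^2|N|(t+|N|)\le C\kappa r(1+\Upsilon)\bH\,.
\]
We insert these bounds in $r\bI'=2\bI+r^3\bD'/(6\bH)-\bI\,r\bH'/\bH$ and find
\[
r\bI'\ge2(\Upsilon^2-\bI^2)-C\bar\kappa r(1+\Upsilon)\,.
\]
Since $\Upsilon^2-\bI^2\ge(\Upsilon-|\bI|)^2$, Young's inequality yields $\bI'\ge-C\bar\kappa(1+\bI)$. By \eqref{e:I1} and \eqref{e:I2}, $1+rh'/h=(1+O(\bar\kappa))(1+\bI)$. Therefore, for $r'\le r$,
\[
0<1+\frac{r'h'(r')}{h(r')}\le(1+C\bar\kappa)\Big(1+\frac{rh'(r)}{h(r)}\Big)\,.
\]
Averaging with respect to $\log r'$ over $[\rho_3,\rho_2]$ and $\log r$ over $[\rho_2,\rho_1]$ proves (ii).
\end{proof}

\section{Proof of Theorem \ref{t:uc}}\label{s:uc}

We may assume $z=0$. Let $Q:=\Theta_T(0)$ and $\theta:=\delta/10$.

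\medskip
{\bf Step 1: the tangent plane.} Choose sheets $M_r$ for $\bB_{4r}$ with errors $O(r^\infty)$. Let $\pi_r$ be the tangent plane of $M_r$ at a point nearest to $0$. By Lemma \ref{l:pde}(i), every tangent cone at $0$ is supported, near its vertex, in a $C^1$ graph. It is therefore a plane with multiplicity $Q$.

So Lemma \ref{l:flat} applies to $T_{0,r}$ as $r\downarrow0$, in coordinates depending on $r$. For $r\le r'\le2r$ it represents both $M_r$ and $M_{r'}$ over a common disk of radius $r$, with slopes $o(1)$ and second derivatives at most $1/r$. The two graphs differ by $O(r^\infty)$, since every fiber meets $\spt(T)$. Interpolation gives $|\pi_r-\pi_{r'}|=O(r^\infty)$. Hence $\pi_r$ converges, at the same rate, to a plane which supports every tangent cone. We take this plane to be $\pi_0$.

Applying Lemma \ref{l:flat} once more, we find minimal maps $f_r$ on $B_r$ with $|D^2f_r|\le1/r$ and
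\begin{equation}\label{e:infinite}
\bh(f_r,r)+|Df_r(0)|=O(r^\infty)\,.
\end{equation}
Fix $\eps_0>0$, small in terms of $m,n,p,a$. After a dilation we may assume that $|y|\le|x|/2$ on $\spt(T)\cap\bC_1$, that \eqref{e:flatT} holds for every $T_{0,r}$ with $r\le1$, and that for $r\le1$
\begin{equation}\label{e:start}
\bh(f_r,r)\le\eps_0r^{4/\theta}\,,\qquad|Df_r(0)|\le r\,,\qquad\|Df_1\|_{C^2}\le\eta/10\,.
\end{equation}

\medskip
{\bf Step 2: a sequence of minimal graphs.} Set
\[
\eps_{j+1}:=\eps_j^{1+\theta}\,,\qquad L_j:=\log(1/\eps_j)\,,\qquad\tau_j:=L_j^{-2}\,.
\]
Starting from $r_0=1$ and $g_0=f_1$, we construct decreasing radii $r_j$ and minimal maps $g_j$ on $B_{r_j}$ such that
\begin{equation}\label{e:induction}
\bh(g_j,r_j)\le\eps_j\,,\qquad r_j\ge\eps_j^\theta\,,\qquad\|Dg_j\|_{C^2}\le\frac\eta{10}+\sum_{i<j}\eps_i^\theta\le\frac\eta5\,.
\end{equation}

Since $0\in\spt(T)$, \eqref{e:induction} implies that the dilation by $1/r_j$ gives an $\eta$-flat triple with $\eps=\eps_j/r_j\le\eps_j^{1-\theta}$. Note that $5\eps^\delta\le\tau_j$. We apply Proposition \ref{p:center} and scale back. This gives a minimal $g_{j+1}$ on $B_{(1-\tau_j)r_j}$ with $\|g_{j+1}-g_j\|_{C^3}\le r_j^{-2}\eps^{a/6}\le\eps_j^\theta$. By \eqref{e:best}, if $\eps_j^\delta\le r\le(1-\tau_j)r_j$ and $f$ is minimal on $B_r$, then
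\begin{equation}\label{e:opt}
\bh(g_{j+1},(1-\tau_j)r)\le CL_j^{2m}\big(\bh(f,r)+\eps_j^{1+\delta}\big)\,.
\end{equation}
We let $r_{j+1}$ be the largest $r\le(1-\tau_j)r_j$ with $\bh(g_{j+1},r)\le\eps_{j+1}$.

By \eqref{e:opt}, we have $r_{j+1}\ge r/2$ whenever $\eps_j^\delta\le r\le r_j/2$ and $\bh(f_r,r)\le\eps_j^2$. By \eqref{e:start} the choice $r=2\eps_{j+1}^\theta$ is allowed, which completes the induction. By \eqref{e:infinite}, for each $0<\theta'\le\theta$ the choice $r=\min\{\eps_j^{\theta'},r_j/2\}$ is allowed for large $j$. Hence
\begin{equation}\label{e:small}
\Delta_j:=\log(r_j/r_{j+1})=o(L_j)\,.
\end{equation}

\medskip
{\bf Step 3: the recursion.} We claim that, if $j$ is large and $\Delta_j\ge1/L_j$, then
\begin{equation}\label{e:recursion}
\frac{\Delta_{j+1}}{L_{j+1}}\ge(1-e_j)\frac{\Delta_j}{L_j}\,,\qquad e_j:=C\Big(r_j+\frac{\log L_j}{L_j}\Big)\,.
\end{equation}
Write $\tau=\tau_j$ and $R:=(1-\tau)^2r_j$. By \eqref{e:opt} with $f=g_j$, we have $\bh(g_{j+1},R)\le CL_j^{2m}\eps_j$. So, after the dilation by $1/R$, the current and $g_{j+1}$ form an $\eta$-flat triple with
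\[
\eps:=CL_j^{2m}\eps_j/R\in[\eps_j,\eps_j^{1-2\theta}]\,,\qquad\kappa\le Cr_j\,.
\]
To check the slope at $0$, take $r=\eps_j^{1/2}$. On $B_r$ the map $g_{j+1}-f_r$ is bounded by $2\eps_j$, and its second derivatives by $2/r$. Interpolation and \eqref{e:start} give $|Dg_{j+1}(0)|\le C\eps_j^{1/4}\le\eps^\delta$. Thus Proposition \ref{p:three} applies. We use it at the radii
\[
\rho_1:=(1-\tau)R\,,\qquad\rho_2:=(1+2\tau)r_{j+1}\,,\qquad\rho_3:=(1-\tau)^2r_{j+2}\,,
\]
divided by $R$, and write $h_i:=R\,h(\rho_i/R)$. These radii are admissible: $\rho_2<\rho_1$ because $\Delta_j\ge L_j\tau$, and $\rho_3\ge\eps_j^{2\theta}\ge\eps^\delta$ by \eqref{e:induction}. Also $10\eps^\delta\le\tau$, and both $\eps^{1+\delta}$ and $\eps_j^{1+\delta}$ are at most $\eps_{j+2}$. Part (i) gives
\[
h_1\le L_j^C\eps_j\,,\qquad h_2\ge L_j^{-C}\eps_{j+1}\,,\qquad h_3\le L_j^C\eps_{j+2}\,.
\]
The second bound uses the maximality of $r_{j+1}$. The third uses \eqref{e:opt} with $f=g_{j+2}$ and $r=r_{j+2}$. Since $\log(\eps_j/\eps_{j+1})=\theta L_j$, part (ii) yields
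\[
\frac{\theta L_{j+1}-C\log L_j}{\Delta_{j+1}+C\tau}\le(1+C\bar\kappa)\,\frac{\theta L_j+C\log L_j}{\Delta_j-C\tau}+C\bar\kappa\,,\qquad\bar\kappa\le Cr_j+L_j^{-1}\,.
\]
As $\tau\le\Delta_j/L_j\le1$, this implies \eqref{e:recursion}.

\medskip
{\bf Step 4: conclusion.} Suppose that $r_j\to0$. Then $e_j\to0$ and $\sum\Delta_j=\infty$, whereas $\sum1/L_j<\infty$. So $\Delta_j\ge1/L_j$ for arbitrarily large $j$. Since $L_{j+1}=(1+\theta)L_j$, induction with \eqref{e:recursion} shows that from one such index on $\Delta_j$ increases and \eqref{e:recursion} keeps holding. Then $r_j$ decays geometrically and $\sum e_j<\infty$. Now \eqref{e:recursion} gives $\liminf\Delta_j/L_j>0$, which contradicts \eqref{e:small}.

Hence $r_j\downarrow r_\infty>0$. The maps $g_j$ converge in $C^3(B_{r_\infty})$ to a map $g_\infty$ with $\bh(g_\infty,r_\infty)=0$. By \eqref{e:flatT}, $\spt(T)\cap\bC_{r_\infty}$ is the graph of $g_\infty$ and $T\res\bC_{r_\infty}\equiv\pm Q\,\bG_{g_\infty}$. So $0$ is a regular point.\qed

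\part{Blow-up and final argument}\label{p:4}

In this part $\sigma\in(m-1,m)$ is fixed, and constants may also depend on $\sigma$.

\section{The linear problem}\label{s:linear}

\begin{lemma}\label{l:linear}
Let $\rho$, $\bb$, $\bS$ be Radon measures on $B_1$, with values in $\R$, $\R^m$ and the symmetric matrices respectively. Assume that
\begin{equation}\label{e:linear}
\begin{pmatrix}\rho&\bb^T\\ \bb&\bS\end{pmatrix}\ge0\,,\qquad\dv\bb=\tr\bS\,,\qquad D\rho=2\bb\,,\qquad2\dv\bS=D\tr\bS\,.
\end{equation}
If $\rho\ne0$, the set of points $x$ where $\rho(B_r(x))=O(r^{m+1/2})$ is $\Ha^\sigma$-null.
\end{lemma}

\begin{proof}
For a center $x$, let $Z:=\cdot-x$ and $\phi:=(1-|Z|^2/r^2)_+$. Define
\[
\bH:=\int\phi^2d\rho\,,\quad\bD:=\int\phi^3d\tr\bS\,,\quad\bE:=\int\phi^2Z\cdot d\bb\,,\quad\bR:=\int\phi^2\,Z\otimes Z:d\bS\,.
\]
The test fields of Section \ref{s:three} give \eqref{e:I1}--\eqref{e:I3}, with $\bD_0=\bD$ and no errors. Where $\bH>0$, the frequency $\bI(x,r):=r^2\bD/(6\bH)=\bE/\bH$ therefore satisfies
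\[
r\bI'=2(\bR/\bH-\bI^2)\ge0\,,\qquad r\big(\log(r^{-m}\bH)\big)'=2\bI\,.
\]
In particular, if $\bH(x,r)>0$, then $\bH(x,r')>0$ for all $r'<r$. So $\spt(\rho)$ is open and closed, and $\bH$ never vanishes. The limit $\bI(x):=\bI(x,0^+)$ is an infimum of continuous quantities. It is thus upper semicontinuous, jointly in $x$ and in the measures. At the points of the statement $\bI(x)\ge\frac14$.

Suppose that $\Ha^\sigma(\{\bI\ge\frac14\})>0$. We use Federer's dimension reduction \cite{Federer70}. At $\Ha^\sigma$-a.e.\ point $x$ of this set, its upper $\Ha^\sigma_\infty$-density is positive. Fix such a point and dilate around it by $1/r$, along radii realizing that density. Multiply the three measures by $1/\bH$, $r/\bH$ and $r^2/\bH$ respectively. By the identities above they are locally bounded. A subsequence converges to a solution of \eqref{e:linear} on $\R^m$, with $\bH(0,1)=1$ and constant frequency $\bI(0,r)=I_0$. By semicontinuity, the limit again satisfies $\Ha^\sigma(\{\bI\ge\frac14\})>0$.

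For the limit, $\bR-2I_0\bE+I_0^2\bH=0$ at the center $0$ and all radii. So $(-I_0,Z)$ lies a.e.\ in the kernel of the matrix in \eqref{e:linear}, and in particular $Z\cdot\bb=I_0\rho$. Consequently a further blow-up at a point $x'\ne0$ satisfies $x'\cdot\bb=0$. This property passes to all later blow-ups. Since $\sigma>m-1$, we can choose each new center outside the span of the previous directions, until they span $\R^m$. We then have $\bb=0$ and hence $\bI=0$ everywhere, a contradiction.
\end{proof}

\section{Persistence of multiplicity $Q$ points}

\begin{proposition}\label{p:blowup}
Let $(T_k,g_k,\eps_k)$ be $\eta_k$-flat with the same $Q$, where $\eta_k\to0$. Assume that
\[
\|\bar y_k-g_k\|_{L^1(B_1)}=o(\eps_k)\,,\qquad\Ha^\sigma_\infty(\{\Theta_{T_k}\ge Q\}\cap\bC_{1/2})\ge c>0\,.
\]
Then the height of $T_k$ satisfies $\bh(g_k,\frac12)=o(\eps_k)$.
\end{proposition}

\begin{proof}
{\bf Step 1: the limit.} By \eqref{e:cacc}, after passing to a subsequence, the images under $\xi$ of
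\[
\eps_k^{-2}|N|^2\|T_k\|\,,\qquad\eps_k^{-2}\,b\,\|T_k\|\,,\qquad\eps_k^{-2}S\,\|T_k\|
\]
converge locally weakly in $B_1$ to measures $\rho$, $\bb$, $\bS$. They satisfy \eqref{e:linear}, by \eqref{e:cs}, Lemma \ref{l:var} and Theorem \ref{t:strong}. In view of \eqref{e:mean}, it suffices to show that $\rho=0$.

Let $\Gamma_k$, $w_i$, $\bar w$ be as in Remark \ref{r:vertical}. On $B_{3/4}$ define
\[
\mathcal V_k:=\eps_k^{-2}\Big(\sum_i|w_i|^2-Q|\bar w|^2\Big)\,,\qquad\mu_k:=|D\mathcal V_k|^2dx+\eps_k^{-2}\,x_\sharp\big(\big|\|T_k\|-\|\Gamma_k\|\big|\res\bC_{3/4}\big)\,.
\]
The function $\mathcal V_k$ is the normalized variance of the points $y_i$, and $0\le\mathcal V_k\le4Q$. By \eqref{e:w} and \eqref{e:strong}, $\mu_k(B_{3/4})\le C$. By the hypothesis on $\bar y_k$ and \eqref{e:w}, $\int|\bar w|^2=o(\eps_k^2)$. Since the slopes of $g_k$ and $\Gamma_k$ tend to zero, it follows that $\mathcal V_k\,dx\rightharpoonup\rho$ in $B_{3/4}$.

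\smallskip
{\bf Step 2: discarding a small set.} Fix $\vartheta\in(\frac12,1)$ with $\vartheta\sigma>m-1$. Set $\ell_k:=\eps_k^{1/\vartheta}$, so that $\eps_k^2\ll\ell_k\ll\eps_k$. Given $r_0\le\frac14$, we call $(x,y)\in\spt(T_k)\cap\bC_{1/2}$ \emph{good} if
\begin{equation}\label{e:good}
\mu_k(B_r(x))\le r^{m-1}\qquad\text{for all }r\in[\ell_k,r_0]\,.
\end{equation}
By the $5r$-covering theorem, the other points lie over balls $B_{5r_i}(x_i)$ with $\ell_k\le r_i\le r_0$ and $\sum r_i^{m-1}\le C$. The part of $\spt(T_k)\cap\bC_{1/2}$ over such a ball has diameter at most $Cr_i+2\eps_k\le Cr_i^\vartheta$. So the points which are not good have content at most $Cr_0^{\vartheta\sigma-m+1}$. We fix $r_0$ so that this is less than $c/2$.

The good points of density at least $Q$ then have content at least $c/2$. Along a subsequence their closures converge in the Hausdorff sense to a compact set $X\times\{0\}$, with $\Ha^\sigma(X)>0$.

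\smallskip
{\bf Step 3: decay on $X$.} Let $z=(x,y)$ be good with $\Theta_{T_k}(z)\ge Q$, and write $\ell=\ell_k$. By (C1) and \eqref{e:good},
\[
\|\Gamma_k\|(\bB_\ell(z))\ge(Q-o(1))\,\omega_m\ell^m-\eps_k^2\ell^{m-1}=(Q-o(1))\,\omega_m\ell^m\,.
\]
On the other hand $\|\Gamma_k\|(\bC_\ell(x))\le(Q+o(1))\,\omega_m\ell^m$. So, outside a subset of $B_\ell(x)$ of measure $o(\ell^m)$, all the points $y_i$ are within $\ell$ of $y$. There $\mathcal V_k\le Q\ell^2/\eps_k^2=o(1)$. Thus the mean of $\mathcal V_k$ on $B_\ell(x)$ is $o(1)$.

By \eqref{e:good} and the Poincar\'e inequality, the means of $\mathcal V_k$ on $B_r(x)$ and $B_{r'}(x)$ differ by at most $Cr^{1/2}$ when $r/2\le r'\le r$ and $\ell\le r\le r_0$. Summing over dyadic scales, the mean on $B_r(x)$ is at most $Cr^{1/2}+o(1)$. In the limit, $\rho(B_r(x))\le Cr^{m+1/2}$ for all $x\in X$ and $r\le r_0$. Lemma \ref{l:linear} now gives $\rho=0$.
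\end{proof}

\begin{corollary}\label{c:dichotomy}
For every integer $Q\ge1$ and every $\lambda>0$ there is $\zeta\in(0,\frac12)$ with the following property. Let $T$ satisfy Assumption \ref{a:main}. If $z\in\bB_1$, $\Theta_T(z)=Q$, $r\le\zeta$ and $\|T\|(\bB_{8r}(z))\le(Q+\zeta)\omega_m(8r)^m$, then
\begin{itemize}
\item[(a)] either $\bd(z,r/4)\le\lambda\,\bd(z,4r)$,
\item[(b)] or $\Ha^\sigma_\infty(\{\Theta_T\ge Q\}\cap\bB_{r/4}(z))\le\lambda r^\sigma$.
\end{itemize}
\end{corollary}

\begin{proof}
Otherwise, take counterexamples with $\zeta\to0$ and rescale them to currents $T_k$ with $z=0$ and $r=1$. By (C2) and (C3), a subsequence of $\V(T_k)$ converges in $\bB_8$ to a cone of density $Q$. Since (b) fails, its points of density at least $Q$ form a set of positive $\Ha^\sigma$ measure. By (C3) the cone is a plane with multiplicity $Q$, which we take to be $\pi_0$.

Let $d_k:=\bd(0,4)$, computed for $T_k$. It is positive because (a) fails. It tends to zero by (C2) and Lemma \ref{l:pde}(iii) with $f=0$. Lemma \ref{l:flat} gives $\eta_k$-flat triples $(T_k,g_k,4d_k)$ with $\eta_k\to0$. Let $g_k^*$ be given by Proposition \ref{p:center}. Then $g_k^*\to0$ in $C^3$ and $\|g_k^*-\bar y_k\|_{L^1}=o(d_k)$. By \eqref{e:best} with $f=g_k$, also $\bh(g_k^*,\frac12)\le Cd_k$. After a dilation by $2$, Proposition \ref{p:blowup} applies to $T_k$ and $g_k^*$. It gives $\bd(0,\frac14)\le\bh(g_k^*,\frac14)=o(d_k)$, so (a) holds for large $k$, a contradiction.
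\end{proof}

\section{Final covering argument}\label{s:cover}

\begin{proof}[Proof of Theorem \ref{t:inf}]
We may assume $\alpha<1$, and we take $\sigma:=m-1+\frac\alpha2$. By (C3), the density is an integer at $\Ha^{m-1+\alpha}$-a.e.\ point of the support. So it suffices to fix integers $Q,K\ge1$ and prove that $\bd(z,r)=O(r^K)$ at $\Ha^{m-1+\alpha}$-a.e.\ point of density $Q$.

Set $\vartheta:=\frac\alpha{2K}$. Let $\lambda$ be small in terms of $\sigma$, $\vartheta$ and the dimensions, and let $\zeta$ be given by Corollary \ref{c:dichotomy}. The points of density $Q$ in $\bB_1$ are covered by countably many sets of the form
\[
X:=\big\{z\in\bB_1:\ \Theta_T(z)=Q\,,\ \ \|T\|(\bB_r(z))\le(Q+\zeta)\omega_mr^m\ \ \forall r\le64r_0\big\}\,,
\]
with $r_0\le\zeta/8$ so small that $\bd(z,32r_0)<\infty$. Fix one of them.

For a ball $\bB=\bB_r(z)$ with $z\in X$ and $r\le r_0$, write $r(\bB):=r$ and $d(\bB):=\bd(z,32r)$. We cover $X\cap\bB$ with balls $\bB'$ centered in $X\cap\bB$ and of radius at most $r/32$, called the \emph{children} of $\bB$. Any such ball satisfies $d(\bB')\le\bd(z,2r)\le d(\bB)$. To choose them, apply Corollary \ref{c:dichotomy} at the radius $8r$.
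\begin{itemize}
\item In case (a), take at most $C$ balls of radius $r/32$. They satisfy $d(\bB')\le\lambda\,d(\bB)$.
\item In case (b), take countably many balls with $\sum r(\bB')^\sigma\le C\lambda r^\sigma$. For small $\lambda$ their radii are at most $r/32$.
\end{itemize}
If $C\lambda^\vartheta\le\frac12$, in both cases we have
\begin{equation}\label{e:children}
\sum_{\bB'}r(\bB')^\sigma\le C\,r(\bB)^\sigma\,,\qquad\sum_{\bB'}r(\bB')^\sigma d(\bB')^\vartheta\le\tfrac12\,r(\bB)^\sigma d(\bB)^\vartheta\,.
\end{equation}

Start from a finite cover of $X$ by balls of radius $r_0$ centered in $X$, and iterate. By the second inequality in \eqref{e:children}, the sum of $r(\bB)^\sigma d(\bB)^\vartheta$ over all generations is finite. Call a child $\bB'$ of $\bB$ \emph{heavy} if $r(\bB')^K<d(\bB)$. By the first inequality,
\[
\sum_{\bB'\text{ heavy}}r(\bB')^{m-1+\alpha}=\sum_{\bB'\text{ heavy}}r(\bB')^{\sigma+K\vartheta}\le C\sum_{\bB}r(\bB)^\sigma d(\bB)^\vartheta<\infty\,.
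\]
Hence $\Ha^{m-1+\alpha}$-a.e.\ $z\in X$ lies in only finitely many heavy balls. Such a point lies in a chain of balls $\bB^0,\bB^1,\dots$, each a child of the previous one. For large $i$ and $r(\bB^{i+1})\le r\le r(\bB^i)$ we obtain
\[
\bd(z,r)\le d(\bB^i)\le r(\bB^{i+1})^K\le r^K\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We have $\spt^p(T)\subset\spt(T)$. By Lemma \ref{l:reduction}, $\sing(T)$ is covered by countably many balls $\bB_r(z)$ for which $T_{z,r}$ satisfies Assumption \ref{a:main}. In each of them, Theorems \ref{t:inf} and \ref{t:uc} show that $\Ha^{m-1+\alpha}$-a.e.\ point of $\spt(T)$ is regular.
\end{proof}

\end{document}
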